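\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\Sch}{\mathcal S}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SF}{sf}

\begin{document}

\title{Twisted Derivatives and the Eta Invariant in a Strong Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the eta invariant of a spin$^c$ Dirac operator can grow with the curvature $F$ of its connection. On a closed Riemannian manifold of dimension $2m+1$ it is $O((1+\|F\|_{C^1})^m)$, and the exponent is optimal. The field may degenerate in any way, and the metric is arbitrary. The proof differentiates kernels with respect to the field, using a twisted derivative and Duhamel's principle. As an application, we show that the remainder in Taubes's asymptotic formula for spectral flow is $O(r^m)$ for every one-form. We also compute the second term when almost every point lies on a characteristic that does not close.
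\end{abstract}

\maketitle

\section{Introduction}

Our aim in this paper is to prove optimal bounds for the eta invariant and the spectral function of a Dirac operator in a strong magnetic field, in every odd dimension. They give the optimal remainder in Taubes's formula for spectral flow. To our knowledge, that remainder was known only for contact forms, under a compatibility condition on the metric.

The method comes from Raich's work on the weighted $\bar\p$-heat equation \cite{Rai}. We treat the field as a parameter and differentiate in it. The derivative is twisted so that its commutator with the operator involves only the curvature, and Duhamel's principle turns the commutator into pointwise estimates.

\subsection{The set-up -- Dirac operators in odd dimensions}
Let $Y$ be a closed connected Riemannian manifold of dimension $n=2m+1\ge3$, and let $S$ be the spinor bundle of a spin$^c$ structure. We identify vectors with covectors. Clifford multiplication $\gamma(v)$ is taken to be self-adjoint, with $\gamma(v)^2=|v|^2$. Locally a spin$^c$ connection is $\nabla=\nabla^{LC}-iA$ with $A$ real, and $F=dA$ is a globally defined two-form. The Dirac operator $D=-i\sum\gamma(e_j)\nabla_{e_j}$ satisfies
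\[
i[D,\vp]=\gamma(d\vp),\qquad
D^2=\nabla^*\nabla+\tfrac14\mathrm{scal}+\gamma(F),\qquad
\gamma(F)=i\sum_{j<k}F_{jk}\gamma(e_j)\gamma(e_k).
\]
If $\psi_k$ is an orthonormal basis of eigenspinors, with eigenvalues $\lambda_k$, set
\[
\tr_yf(D)=\sum_kf(\lambda_k)|\psi_k(y)|^2,\qquad
N_y(\mu)=\sum_{|\lambda_k|\le\mu}|\psi_k(y)|^2 .
\]

We use two classical results. Bismut and Freed \cite[Theorem 2.4]{BF} show that $\tr_y(De^{-tD^2})=O(t^{1/2})$ as $t\to0$, uniformly in $y$. Hence the eta invariant is
\[
\eta(D)=\int_Y\eta_y\,dy,\qquad
\eta_y=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\tr_y(De^{-tD^2})\,dt .
\]
Next, for a smooth real one-form $a$, let $D_r=D-r\gamma(a)$ be the Dirac operator of $\nabla-ira$. Let $\SF(r)$ be the spectral flow from $D_0$ to $D_r$, and put $\bar\eta=\frac12(\eta+\dim\ker)$. For the appropriate orientation of $Y$, the Atiyah--Patodi--Singer theorem \cite{APS} gives
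\begin{equation}\label{eq:APS}
\SF(r)=\bar\eta(D_r)-\bar\eta(D_0)+\frac1{2\pi}\int_0^r\!\int_Y\hat A(Y)\wedge a\wedge e^{(F+s\,da)/2\pi}\,ds .
\end{equation}

\section{Discussion of the problem}

\subsection{Spectral flow and $\eta(D_r)$}
Taubes estimated $\SF(r)$ for large $r$ in his proof of the three-dimensional Weinstein conjecture \cite{Ta1}, and in all odd dimensions in \cite{Ta2}. The main term has order $r^{m+1}$, and by \eqref{eq:APS} the remainder is governed by $\bar\eta(D_r)$. Tsai \cite{Ts1,Ts2} studied whether the remainder is $O(r)$ for contact forms in dimension three, and proved this, or this up to logarithms, for special classes of them.

For a general one-form, the best bound we know of is Savale's $\bar\eta(D_r)=o(r^{m+1/2})$ \cite{Sa1}. His computation on circle bundles shows that nothing better than $O(r^m)$ can hold. In \cite{Sa2} he reaches $O(r^m)$ by a Birkhoff normal form, provided that $a$ is contact and the metric is \emph{suitable}. The latter condition requires the eigenvalues of $da$ to have constant ratios on $Y$. With a stronger condition on the metric and a nonresonant Reeb flow, he computes $\lim r^{-m}\eta(D_r)$ \cite{Sa3}.

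\subsection{$D^2$ as a Pauli operator}
A bound on $N_y$ is a bound on the density of low-energy states of the Pauli operator $D^2$. On $\R^3$, Erd\H os and Solovej \cite{ES} show that the density of zero modes grows at most linearly with the field strength, with constants that involve several derivatives of the field. They compare with a constant field along a field line. On contact three-manifolds, Tsai \cite{Ts2} obtains sharp sup-norm bounds by showing, as in \cite{Ta1}, that one component of the spinor is small. We use both the field lines and this smallness in Section \ref{sec:low}.

\subsection{Derivatives in the field}
Raich \cite{Rai} estimates derivatives in $\tau$ of the heat kernel of a planar Pauli operator whose field is a multiple of $\tau\triangle p$. The commutator with $\p/\p\tau$ contains the potential, which the geometry does not control. He therefore uses $e^{i\tau T}\frac\p{\p\tau}e^{-i\tau T}$ for a suitable twist $T$, and solves the resulting inhomogeneous equation by Duhamel's principle. Proposition \ref{prop:deriv} carries this idea over to Dirac operators. Factoring out a magnetic phase is also the basis of the gauge invariant perturbation theory of Cornean and Nenciu; see \cite{Ne}.

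\section{Results}

The constants in the first two theorems depend only on the Riemannian manifold $Y$. In particular they do not depend on the spin$^c$ structure, so the theorems also apply to high powers of a line bundle.

\begin{thm}\label{thm:eta}
For every smooth spin$^c$ connection on $Y$,
\[
|\eta(D)|+\dim\ker D\le C\,(1+\|F\|_{C^1})^m .
\]
\end{thm}

\begin{thm}\label{thm:size}
For every smooth spin$^c$ connection, every $y\in Y$ and every $\mu\ge1$,
\[
N_y(\mu)\le C\mu\,(\mu^2+\|F\|_{C^1})^m .
\]
\end{thm}

\begin{cor}\label{cor:sf}
For every metric and every smooth real one-form $a$, as $r\to\infty$,
\[
\SF(r)=\frac{r^{m+1}}{(2\pi)^{m+1}(m+1)!}\int_Ya\wedge(da)^m+O(r^m).
\]
\end{cor}

To state the last result we need some notation, which is also used in all the proofs. At each point there is an orthonormal basis with
\[
F=\sum_{j=1}^mb_j\,e_{2j-1}\wedge e_{2j},\qquad b_1\ge\dots\ge b_m\ge0 .
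\]
Put $b=b_m$ and $\sigma_j=i\gamma(e_{2j-1})\gamma(e_{2j})$. The $\sigma_j$ are commuting involutions whose joint eigenspaces are lines, and $\gamma(F)=\sum b_j\sigma_j$. Where $b>0$, the lowest eigenspace of $\gamma(F)$ is the line on which every $\sigma_j=-1$. We choose the sign of $\nu=e_n$ so that $\gamma(\nu)=1$ on this line. Then $\nu$ is a smooth unit vector field on $\{b>0\}$ that spans $\ker F$. Its integral curves are the \emph{characteristics} of $F$.

\begin{thm}\label{thm:limit}
Suppose that $(da)^m\ne0$ almost everywhere, and that the closed characteristics of $da$ fill a set of measure zero. Then $\dim\ker D_r=o(r^m)$ and
\[
\lim_{r\to\infty}\frac{\eta(D_r)}{r^m}=\frac1{2(2\pi)^{m+1}}\int_Yb_1\cdots b_m\sum_{j=1}^md\nu(e_{2j-1},e_{2j})\,dy ,
\]
where $b_j$, $e_j$ and $\nu$ are those of the two-form $da$.
\end{thm}

Together with \eqref{eq:APS}, this determines $\SF(r)$ up to $o(r^m)$.

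\section{Spectral flow and sharpness}

\begin{proof}[Proof of Corollary \ref{cor:sf}]
The integral in \eqref{eq:APS} is a polynomial in $r$ of degree at most $m+1$, and its top term is the stated one. Theorem \ref{thm:eta} gives $\bar\eta(D_r)=O(r^m)$.
\end{proof}

The exponent $m$ cannot be lowered. On $(\R/2\pi\mathbb Z)^n$, the field $F=\frac k{2\pi}\sum dx_{2j-1}\wedge dx_{2j}$, with trivial holonomy in $x_n$, has $\dim\ker D=k^m$. For Corollary \ref{cor:sf}, sharpness follows from the circle bundles of \cite{Sa1}.

When $n=3$, the $C^1$ norm cannot be replaced by a $C^\alpha$ norm with $\alpha<1$. Start from the trivial connection on the flat torus and take $a=cN(\cos Nx_3\,dx_1+\sin Nx_3\,dx_2)$ and $r=1$. Eigenvalues move by at most $cN$, so $|\SF(1)|\le C(1+cN)^3$. The integral term in \eqref{eq:APS} has absolute value $\pi c^2N^3$. For a small fixed $c$, it follows that $|\bar\eta(D_1)|\gtrsim N^3$, whereas $\|da\|_{C^\alpha}\les N^{2+\alpha}$.

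\section{Constant fields, Duhamel's principle, and derivatives in the field}

\subsection{Digression -- the plan of the proof}
From now on $R\ge\|F\|_{C^1}$, and $R$ exceeds a large constant that depends on $Y$. We use operator norms for $F$ and $\nabla F$. Thus $b_1\le R$, the function $b$ is $R$-Lipschitz, and differentiating $\iota_\nu F=0$ gives $|\nabla\nu|\le R/b$. Implicit constants may depend on $Y$, and on finitely many Schwartz seminorms of the functions that we apply to $D$.

Kato's inequality and the formula for $D^2$ give $\tr_ye^{-tD^2}\les e^{CRt}t^{-n/2}$ for $t\le1$. Hence
\begin{equation}\label{eq:kato}
N_y(\mu)\les\mu^n\qquad(\mu\ge\sqrt R).
\end{equation}
At $\mu=\sqrt R$ this is larger than $R^m$ by a factor $\sqrt R$, which we must recover by cancellation. The dividing scale is
\[
\kappa(y)=\max\{b(y)^{1/2},R^{1/3}\}.
\]
At energies between $\kappa$ and $\sqrt R$ we compare $D$ with a constant field operator. One derivative in the field bounds each dyadic piece of $\eta_y$ by $R^m$, and a mixed second derivative makes the pieces summable. Below $\kappa$ this comparison fails. There we show that spinors travel along the characteristics at unit speed, and we commute $D$ with arclength.

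\subsection{Preliminary computations}
On $\R^n$ let $B=\sum\beta_j\,dx_{2j-1}\wedge dx_{2j}$ with $\beta_1\ge\dots\ge\beta_m\ge0$. Put $z_j=(x_{2j-1},x_{2j})$, $\gamma_k=\gamma(e_k)$, and
\[
\omega_j=x_{2j-1}dx_{2j}-x_{2j}dx_{2j-1},\quad
A^B=\tfrac12\sum\beta_j\omega_j,\quad
X_k=-i\p_k-A^B_k,\quad P_B=\sum\gamma_kX_k .
\]
We normalize $e_n$ so that $\gamma_n=\prod(-\sigma_j)$. Let
\[
\Theta=\prod(1+\beta_j),\qquad \Lambda=1+\beta_1^{1/2},\qquad \|u\|_{p,s}=\|\ip x^su\|_{L^p}.
\]

\begin{lem}\label{lem:sob}
Let $2\le p\le2n$, $\frac1q=\frac1p-\frac1{2n}$ and $s\in\R$. For Schwartz spinors $u$, uniformly in $B$,
\[
\Theta^{-1/2n}\|u\|_{q,s}+\Lambda^{-1}\|Xu\|_{p,s}\les\|P_Bu\|_{p,s}+\|u\|_{p,s}.
\]
\end{lem}

\begin{proof}
We have $P_B^2=\sum X_k^2+\sum\beta_j\sigma_j$. With $c_j=\beta_j\coth t\beta_j\in[1/t,\beta_j+1/t]$, Mehler's formula reads
\begin{equation}\label{eq:mehler}
e^{-tP_B^2}(x,0)=\frac{e^{-x_n^2/4t}}{\sqrt{4\pi t}}\prod_jk^j_t(z_j)e^{-t\beta_j\sigma_j},\qquad
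k^j_t(z)=\frac{\beta_je^{-c_j|z|^2/4}}{4\pi\sinh t\beta_j}.
\end{equation}
Since $\gamma(\omega_j)=-i\gamma(z_j)\sigma_j$ and $(\coth t\beta_j+\sigma_j)e^{-t\beta_j\sigma_j}=1/\sinh t\beta_j$,
\begin{equation}\label{eq:dmehler}
(\gamma_{2j-1}X_{2j-1}+\gamma_{2j}X_{2j})\big(k^j_te^{-t\beta_j\sigma_j}\big)=\frac{i\beta_j}{2\sinh t\beta_j}\gamma(z_j)k^j_t .
\end{equation}
By magnetic translation invariance, $(P_B-i)^{-1}=\int_0^\infty e^{-t}(P_B+i)e^{-tP_B^2}dt$ is therefore dominated by convolution with
\[
C\int_0^\infty e^{-t}(1+t^{-1/2})K_t\,dt,\qquad K_t(x)=t^{-1/2}e^{-x_n^2/8t}\prod_jc_je^{-c_j|z_j|^2/8}.
\]
The norm of $\ip x^{|s|}K_t$ in $L^{2n/(2n-1)}$ is $\les\ip t^{|s|}(1+t^{-1/4})\Theta^{1/2n}$. Young's inequality gives the bound for $u$.

On a ball of radius $1/\Lambda$, a change of gauge makes the potential $O(\Lambda)$. The interior $L^p$ estimate for the flat Dirac operator then bounds $Xu$ on the half ball by $\|P_Bu\|_{L^p}+\Lambda\|u\|_{L^p}$ on the ball. Summing over a cover of bounded overlap gives the bound for $Xu$.
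\end{proof}

We write $\delta_y$ for the delta function at $y$ times an arbitrary unit spinor.

\begin{lem}\label{lem:LLL}
Let $f_1,f_2\in C_c^\infty(\{\lambda^2<2\beta_m\})$. Then $(1-\gamma_n)f_1(P_B)=0$. If $f_2=1$ on $\supp f_1$, then also $f_1(P_B)\,x_nf_2(P_B)\delta_0=0$.
\end{lem}

\begin{proof}
Write $P_B=P'+\gamma_nX_n$, where $P'$ acts on $\R^{2m}$ and anticommutes with $\gamma_n$. The spectrum of $P'^2$ consists of the numbers $\sum2k_j\beta_j$ with integers $k_j\ge0$. On its kernel every $\sigma_j=-1$, so $\gamma_n=1$ there. If $\Pi$ projects onto this kernel, it follows that $f_i(P_B)=\Pi\otimes f_i(X_n)$. Finally, in one variable, $f_1(X_n)x_nf_2(X_n)\delta_0=i(f_1f_2')(X_n)\delta_0=0$.
\end{proof}

\subsection{The twisted derivative}\label{sub:twist}
Call $\mu$ \emph{admissible at $y$} if $\kappa(y)/2\le\mu\le\sqrt R$. Fix such $y$ and $\mu$, and put $L=R^{1/8}$. Take normal coordinates at $y$ along the basis $e_k$, together with the radially parallel frame. Dilate the coordinates by $\mu$, and multiply spinors by the square root of the volume density so that the identification is unitary. Then $\delta_y$ becomes $\mu^{n/2}\delta_0$, and for $|x|\le2L$,
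\[
\mu^{-1}D=\sum(\gamma_k+h_k)(-i\p_k-A_k)+V,\qquad |h_k|\les\mu^{-2}|x|^2,\quad|V|\les\mu^{-2}\ip x .
\]
Moreover $|dA-B|\les R\mu^{-3}|x|$, where $B=\mu^{-2}F(y)$.

Consider the flat Dirac operators with potentials $A^B+\theta(A-A^B)$. Their commutator with $\p_\theta$ contains $A-A^B$, for which we have no bound. Following \cite{Rai}, we use instead
\[
M=e^{i\theta T}\frac\p{\p\theta}e^{-i\theta T},\qquad T(x)=\int_0^1A_{tx}(x)\,dt .
\]
The commutator of $M$ with these operators is $-\gamma(\alpha)$, where
\[
\alpha=A-A^B-dT=\int_0^1t\,\iota_x(dA-B)_{tx}\,dt,\qquad|\alpha|\les R\mu^{-3}|x|^2 .
\]
We conjugate by $e^{i\theta T}$ once and for all. This turns $M$ into $\p_\theta$ and $A$ into $A^B+\alpha$, and it does not change kernels on the diagonal.

Let $\zeta$ be a standard cutoff, equal to $1$ for $|x|\le L$ and supported in $|x|<2L$. Define the symmetric operators
\[
W_0=\zeta\Big(\sum h_k(X_k-\alpha_k)+V\Big)\zeta,\qquad
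W_1=-\gamma(\zeta\alpha),\qquad W_2=\tfrac12\beta_m\gamma(\omega_m),
\]
and set $P_\theta=P_B+\theta_0W_0+\theta_1W_1+\theta_2W_2$ for $\theta\in[0,1]^3$. The operator $\tilde P=P_{(1,1,0)}$ equals $\mu^{-1}D$ on $|x|\le L$. The operator $P_{(0,0,1)}$ is $P_B$ with $\beta_m$ replaced by $0$. Put
\[
\ep_0=\sqrt R\,\mu^{-3},\qquad\ep_1=R\mu^{-3},\qquad\ep_2=b(y)\mu^{-2}.
\]
These numbers are bounded, and since $\Lambda\les\sqrt R/\mu$,
\begin{equation}\label{eq:W}
|W_0u|\les\ep_0\ip x^6(\Lambda^{-1}|Xu|+|u|),\qquad|W_iu|\les\ep_i\ip x^6|u|\quad(i=1,2).
\end{equation}
Each $P_\theta$ is elliptic and self-adjoint, has propagation speed at most $2$, and has a constant field outside a compact set. Its unitary group acts on Schwartz spinors with polynomial growth in time, and depends smoothly on $\theta$. This justifies the differentiations below.

\subsection{Mixed derivatives of $f(P_\theta)$}
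In the rest of the paper $\p_i=\p/\p\theta_i$. Let $\p^J$ be one of $1,\p_0,\p_1,\p_2,\p_1^2,\p_1\p_2$, and let $\ep^J$ be the corresponding product of the $\ep_i$.

\begin{prop}\label{prop:deriv}
There is $s_0=s_0(n)$ such that, for $f\in\Sch(\R)$, $s\in\R$, and $R$ large in terms of $s$,
\begin{gather}
\|\p^Jf(P_\theta)\psi\|_{2,s}+\Theta^{-1/2}\|\p^Jf(P_\theta)\psi\|_{\infty,s}\les\ep^J\|\psi\|_{2,s+s_0},\label{eq:op}\\
\|\p^Jf(P_\theta)\delta_0\|_{2,s}\les\ep^J\Theta^{1/2},\qquad|\p^Jf(P_\theta)(0,0)|\les\ep^J\Theta.\label{eq:ker}
\end{gather}
\end{prop}

Only finitely many values of $s$ will be used.

\begin{proof}
Write $P=P_\theta$. The coefficient of $Xu$ in $(P-P_B)u$ is $O(L^2\mu^{-2})$, and $\Lambda L^2\mu^{-2}\les R^{-1/4}$. This term can therefore be absorbed in Lemma \ref{lem:sob}, which gives
\begin{equation}\label{eq:apriori}
\Theta^{-1/2n}\|u\|_{q,s}+\Lambda^{-1}\|Xu\|_{p,s}\les\|Pu\|_{p,s}+\|u\|_{p,s+6}.
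\end{equation}
In particular,
\begin{equation}\label{eq:W0}
\|W_0u\|_{p,s}\les\ep_0\big(\|Pu\|_{p,s+12}+\|u\|_{p,s+12}\big).
\end{equation}

By finite propagation speed, $e^{itP}$ has norm $\les\ip t^{|s|}$ for $\|\cdot\|_{2,s}$. Duhamel's principle gives
\[
\p_je^{itP}=i\int_0^te^{i(t-\tau)P}W_je^{i\tau P}\,d\tau .
\]
Apply this once or twice, integrate against $\hat f(t)$, and use \eqref{eq:W}. This proves the $L^2$ part of \eqref{eq:op} for every $\p^J$ except $\p_0$. For $\p_0$, \eqref{eq:W0} gives the same bound with an extra term $\ep_0\|P\psi\|_{2,s+12}$. To remove it, put $G=(P-i)^{-1}=i\int_0^\infty e^{-t-itP}dt$ and $f_1(\lambda)=(\lambda-i)f(\lambda)$. Both $G$ and $PG$ are bounded on the weighted $L^2$ spaces, and
\[
\p_0f(P)=(\p_0f_1(P))G-f(P)W_0G .
\]

Now suppose that, for some $p\in[2,2n]$ and some $s_1$,
\[
\|\p^Jf(P)\psi\|_{p,s}\les\ep^J\Theta^{1/2-1/p}\|\psi\|_{2,s+s_1}\quad\text{for all }f,s,J.
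\]
Differentiating $Pf(P)=(\lambda f)(P)$ expresses $P\,\p^Jf(P)$ as $\p^J(\lambda f)(P)$ minus terms $W_i\p^{J'}f(P)$ with $\p_i\p^{J'}=\p^J$. The operator $W_0$ occurs only with $\p^{J'}=1$. By \eqref{eq:W} and \eqref{eq:W0}, $P\,\p^Jf(P)\psi$ obeys the same $L^p$ bound with a larger $s_1$. Then \eqref{eq:apriori} gives the bound with $1/p$ lowered by $1/2n$. After $n$ steps we reach $p=\infty$, and \eqref{eq:op} is proved.

The first part of \eqref{eq:ker} is dual to the $L^\infty$ bound at $x=0$. Every Schwartz function is a product $f_1\bar f_2$ of two Schwartz functions \cite{PV}. The second part follows by applying the product rule to $\ip{f_1(P)\delta_0,f_2(P)\delta_0}$.
\end{proof}

Fix an odd $f\in\Sch(\R)$. For a real one-form $\alpha\in C_c^\infty$, let
\[
\mathcal L_B(\alpha)=\frac d{d\theta}\Big|_{\theta=0}\tr f\big(P_B-\theta\gamma(\alpha)\big)(0,0).
\]
The proof above used only \eqref{eq:W} about $W_1$, so
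\begin{equation}\label{eq:L}
|\mathcal L_B(\alpha)|\les\Theta\sup\ip x^{-6}|\alpha(x)| .
\end{equation}

\begin{lem}\label{lem:sym}
We have $f(P_B)(0,0)=0$. If $\beta_m=0$, then $\mathcal L_B=0$.
\end{lem}

\begin{proof}
If the coefficients of $\alpha$ are odd, the map $u(x)\mapsto u(-x)$ anticommutes with $P_B-\theta\gamma(\alpha)$. Hence $f(P_B-\theta\gamma(\alpha))(0,0)=0$. This gives the first claim, and shows that $\mathcal L_B$ vanishes on such forms.

Let $\beta_m=0$, and write $x=(x',x'')\in\R^{2m-2}\times\R^3$. The group $H=SO(2)^{m-1}\times SO(3)$ preserves $A^B$, and its elements lift to unitary maps of the spinor space. So $\mathcal L_B$ is $H$-invariant, and by averaging we may assume $\alpha(hx)=h\alpha(x)$ for $h\in H$. The rotations that fix $x''$ force the $\R^3$ component of $\alpha(x)$ to be a multiple of $x''$. Choose $h\in H$ equal to $-I$ on $\R^{2m-2}$ and with $hx''=-x''$. Then $\alpha(-x)=h\alpha(x)=-\alpha(x)$, so $\mathcal L_B(\alpha)=0$.
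\end{proof}

\section{Size estimates and cancellation above the scale $\kappa$}

To pass between $Y$ and $\R^n$, split $f\in\Sch(\R)$ as $f^\flat+f^\sharp$. Here the Fourier transform of $f^\flat$ is supported in $[-L/10,L/10]$, and $f^\sharp=O(R^{-N})$ in $\Sch$ for every $N$. The operators $f^\flat(\tilde P)$ and $f^\flat(D/\mu)$ enlarge supports by at most $L/5$, and they agree on distributions supported in $|x|\le L/2$. The operators $f^\sharp(\tilde P)$ and $f^\sharp(D/\mu)$ have norm $O(R^{-N})$ on $L^2$. Their values on the delta function are $O(R^{-N})$ in the weighted $L^2$ norms, by \eqref{eq:ker} and \eqref{eq:kato}. These errors are negligible in all that follows, and we call this step \emph{transference}.

Let $\varrho_y=\operatorname{dist}(\cdot,y)$ and $Q=1-\gamma(\nu)$. We write $\|v\|_U$ for the $L^2$ norm on $U\subset Y$.

\begin{prop}\label{prop:high}
Let $\mu$ be admissible at $y$, and let $f\in\Sch(\R)$.
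\begin{enumerate}
\item[(a)] $\|(1+\mu\varrho_y)^2f(D/\mu)\delta_y\|^2\les\mu^3R^{m-1}$. In particular, $N_y(\mu)\les\mu^3R^{m-1}$.
\item[(b)] If $f$ is odd, then $|\tr_yf(D/\mu)|\les R^m\kappa(y)^2/\mu^2$.
\item[(c)] Suppose that $b\gtrsim\mu^2$ on the ball $B(y,1/\mu)$ and that $\supp f\subset\{\lambda^2<2b(y)/\mu^2\}$. If $v=f(D/\mu)v$, then
\[
\|Qv\|_{B(y,1/\mu)}\les R\mu^{-3}\|(1+\mu\varrho_y)^{-n}v\| .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Since $b(y)\le4\mu^2$, we have $\mu^n\Theta=\mu\prod(\mu^2+b_j)\les\mu^3R^{m-1}$. So (a) follows from \eqref{eq:ker} by transference.

For (b), let $w(\theta)=\tr f(P_\theta)(0,0)$. Lemma \ref{lem:sym} gives $w(0,0,0)=0$ and $\p_1w(0,0,1)=0$. The bounds for $\p_1^2$ and $\p_1\p_2$ in \eqref{eq:ker} then give $|\p_1w(0,\theta_1,0)|\les\ep_1(\ep_1+\ep_2)\Theta$. Integrating in $\theta_1$ and then in $\theta_0$,
\[
\mu^n|w(1,1,0)|\les\mu^3R^{m-1}\big(\ep_0+\ep_1(\ep_1+\ep_2)\big)=R^m(R^{-1/2}+\ep_1+\ep_2).
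\]
Since $R^{-1/2}\le\ep_1$ and $\ep_1+\ep_2\les\kappa^2/\mu^2$, transference proves (b).

For (c), let $v'$ be the restriction of $v$ to $|x|\le L/2$. On $|x|\le1$, transference replaces $v$ by $f(\tilde P)v'$. By \eqref{eq:op}, this differs there from $f(P_B)v'$ by $O(\ep_1\|v'\|_{2,-n})$ in $L^2$. Lemma \ref{lem:LLL} gives $(1-\gamma_n)f(P_B)v'=0$. Finally, $\gamma(\nu)-\gamma_n=O(\ep_1)$ on $|x|\le1$, because $|\nabla\nu|\les R/\mu^2$.
\end{proof}

\section{Size estimates and cancellation below the scale $\kappa$}\label{sec:low}

Fix $y$, and put $\ell=c_0b(y)/R$, where $c_0$ is a small constant depending on $Y$. Call $y$ \emph{regular} if $b(y)^{1/2}\ell\ge64$. If $y$ is not regular, then $\kappa(y)\les R^{1/3}$, and Proposition \ref{prop:high}(a) gives
\begin{equation}\label{eq:irreg}
N_y(\kappa(y))\les R^m .
\end{equation}
Assume now that $y$ is regular. Then $\kappa=\kappa(y)=b(y)^{1/2}$. Set
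\[
U=B(y,\ell),\qquad\ep=\frac1{\kappa\ell}\sim\frac R{\kappa^3},\qquad\Omega=\kappa^3R^{m-1},\qquad\text{so that }\ep\Omega\sim R^m .
\]
On $B(y,10\ell)$ we have $\kappa^2/2\le b\le2\kappa^2$, so $\mu=\kappa$ is admissible at every point of this ball.

Fix an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Let $\mathcal H$ be the span of the eigenspinors with $|\lambda_k|\le\kappa/2$. Put $u_\mu=\chi(D/\mu)\delta_y$ and $u=u_{\kappa/2}\in\mathcal H$. By Proposition \ref{prop:high}(a),
\begin{equation}\label{eq:u}
\|u\|+\kappa\|\varrho_yu\|\les\Omega^{1/2}.
\end{equation}

\subsection{The commutator with arclength}
In normal coordinates at $y$, rescaled so that $\ell$ becomes $1$, the field $\nu$ is within $O(c_0)$ of the constant field $\nu(y)$ in $C^1(B(y,10\ell))$. The time needed to flow along $\nu$ from the hyperplane $\nu(y)^\perp$ is therefore a smooth function on $B(y,2\ell)$ with bounded gradient. Multiplying it by a cutoff, we obtain a real $\vp\in C^\infty(Y)$ with
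\begin{equation}\label{eq:phi}
|d\vp|\les1,\qquad d\vp(\nu)=1\text{ on }U,\qquad
|\vp(\exp_yx)-\ip{x,\nu(y)}|\les|x|^2/\ell .
\end{equation}
The last estimate follows by integrating $\nu-\nu(y)=O(|x|/\ell)$ along the flow when $|x|\le\ell$, and it is trivial otherwise. Put $Z=i[D,\vp]-1=\gamma(d\vp)-1$.

\begin{lem}\label{lem:Z}
For $v,v'\in\mathcal H$,
\begin{equation}\label{eq:Z}
|\ip{Zv,v'}|\les\ep\|v\|\,\|v'\|+\|v\|_{Y\setminus U}\|v'\|_{Y\setminus U}.
\end{equation}
Also,
\begin{equation}\label{eq:top}
\|\chi(4D/\kappa)\vp u\|\les\ep\kappa^{-1}\Omega^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:high}(c) at each $z\in B(y,2\ell)$, with $\mu=\kappa$ and $f=\chi$. Squaring and integrating against $\kappa^ndz$ gives $\|Qv\|_U\les\ep\|v\|$. For every covector $\xi$, the Clifford relations give
\begin{equation}\label{eq:cliff}
2\big(\gamma(\xi)-\xi(\nu)\big)=Q\gamma(\xi)+\gamma(\xi)Q .
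\end{equation}
Taking $\xi=d\vp$ on $U$, and using that $Z$ is bounded elsewhere, proves \eqref{eq:Z}.

For \eqref{eq:top}, use the coordinates of \S\ref{sub:twist} with $\mu=\kappa$. There $\kappa\vp=x_n+O(\ep|x|^2)$ by \eqref{eq:phi}. By transference and \eqref{eq:ker},
\[
\kappa\,\chi(4D/\kappa)\vp u=\kappa^{n/2}\chi(4\tilde P)\,x_n\chi(2\tilde P)\delta_0+O(\ep\Omega^{1/2})\quad\text{in }L^2 .
\]
By \eqref{eq:ker} and \eqref{eq:op}, replacing $\tilde P$ by $P_B$ in the two factors costs another $O(\ep\Omega^{1/2})$. What remains vanishes by Lemma \ref{lem:LLL}, since $\beta_m=1$.
\end{proof}

Let $g\in\Sch(\R)$ have primitive $G$. For $v,v'\in\mathcal H$, Duhamel's formula for the commutator is
\begin{equation}\label{eq:duh}
\begin{gathered}
\ip{i[G(D),\vp]v,v'}=\ip{g(D)v,v'}+\mathcal E_g(v,v'),\\
\mathcal E_g(v,v')=\frac1{2\pi}\int_\R\hat g(t)\int_0^1\ip{Ze^{i\tau tD}v,e^{-i(1-\tau)tD}v'}\,d\tau\,dt .
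\end{gathered}
\end{equation}
Indeed, for eigenspinors with eigenvalues $\lambda$ and $\lambda'$, both sides equal $\ip{(1+Z)v,v'}\int_0^1g(\tau\lambda+(1-\tau)\lambda')\,d\tau$.

\subsection{Size estimates -- Proof of Theorem \ref{thm:size}}
The next argument is a form of Putnam's positive commutator method \cite{Pu}. Put $\Xi(\mu)=\Omega\mu/\kappa=b(y)R^{m-1}\mu$.

\begin{prop}\label{prop:lowsize}
If $1/\ell\le\mu\le\kappa$, then $N_y(\mu)\les\Xi(\mu)$. In particular, $N_y(2/\ell)\les R^m$.
\end{prop}

\begin{proof}
By monotonicity and Proposition \ref{prop:high}(a), we may assume $2/\ell\le\mu\le\kappa/4$. Choose $g_0\in\Sch$ with $g_0\ge0$, $g_0\ge1$ on $[-1,1]$, and $\supp\hat g_0\subset[-1,1]$. Apply \eqref{eq:duh} with $g=g_0(\cdot/\mu)$ and $v=v'=u$.

We can take $|G|\les\mu$, and $|\vp|\les\varrho_y$. By \eqref{eq:u}, the left side is $O(\Omega\mu/\kappa)$. Only times $|t|\le\ell/2$ occur in $\mathcal E_g$, and for these, finite propagation speed and \eqref{eq:u} give
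\[
\|e^{itD}u\|_{Y\setminus U}\le\|u\|_{\{\varrho_y\ge\ell/2\}}\les\ep\Omega^{1/2}.
\]
By \eqref{eq:Z}, $|\mathcal E_g(u,u)|\les\ep\Omega\le\Xi(\mu)$. Thus $\ip{g(D)u,u}\les\Xi(\mu)$. Since $\chi(2\lambda/\kappa)=1$ for $|\lambda|\le\mu$, summing over an orthonormal basis of $S_y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
Take $R\sim1+\|F\|_{C^1}$. For $\mu\ge\sqrt R$ use \eqref{eq:kato}. For $1\le\mu\le\sqrt R$ we need $N_y(\mu)\les\mu R^m$. If $\mu\ge\kappa(y)$, this follows from Proposition \ref{prop:high}(a). If $\mu\le\kappa(y)$, use \eqref{eq:irreg} when $y$ is not regular, and Proposition \ref{prop:lowsize} at the scale $\max\{\mu,1/\ell\}$ when it is.
\end{proof}

\subsection{Cancellation for odd functions}
Call $\mu$ \emph{dyadic} if $\mu/\kappa(y)$ is an integer power of $2$.

\begin{prop}\label{prop:lowcancel}
Let $g_0$ be real, smooth, odd and supported in $[-1,1]$. For dyadic $\mu\in[1/\ell,\kappa/8]$,
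\[
|\tr_yg_0(D/\mu)|\les R^m\Big(\frac\mu\kappa+\frac1{\mu\ell}\Big).
\]
\end{prop}

\begin{proof}
Write $[v]_\mu=\|v\|+\mu\|\varrho_yv\|$. Since $\varrho_y$ is $1$-Lipschitz, $\|[\varrho_y,e^{itD}]\|\le|t|$, and hence $\|[\varrho_y,f(D/\mu)]\|\les1/\mu$ for $f\in\Sch$. The identity $u_{\mu'}=\chi(D/\mu')u_{2\mu'}$ gives
\[
\|\varrho_yu_{\mu'}\|\le\|\varrho_yu_{2\mu'}\|+C\|u_{2\mu'}\|/\mu' .
\]
Start from \eqref{eq:u}, use Proposition \ref{prop:lowsize}, and sum the geometric series. This yields
\begin{equation}\label{eq:moment}
[u_{\mu'}]_{\mu'}\les\Xi(\mu')^{1/2}\qquad\text{for dyadic }\mu'\in[1/\ell,\kappa/2].
\end{equation}
We also have $\|e^{itD}v\|_{Y\setminus U}\le\ell^{-1}(\mu^{-1}+|t|)[v]_\mu$. With $\vartheta=\ep+(\mu\ell)^{-2}$, it follows from \eqref{eq:Z} that
\begin{equation}\label{eq:E}
|\mathcal E_{f(\cdot/\mu')}(v,v')|\les\vartheta\,[v]_\mu[v']_\mu\qquad(f\in\Sch,\ \mu'\ge\mu,\ v,v'\in\mathcal H).
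\end{equation}

Because $g_0$ is odd, $g=g_0(\cdot/\mu)$ has a primitive $G$ supported in $[-\mu,\mu]$. Put $v=u_{4\mu}$ and $q=G(D)v$, so that $[q]_\mu\les\mu\,\Xi(\mu)^{1/2}$. By \eqref{eq:duh}, \eqref{eq:moment} and \eqref{eq:E},
\[
|\ip{g(D)\delta_y,\delta_y}|=|\ip{g(D)v,v}|\le2|\ip{\vp v,q}|+C\vartheta\,\Xi(\mu).
\]
To estimate $\ip{\vp v,q}$, write $v=u-\sum v_{\mu'}$, where $v_{\mu'}=u_{2\mu'}-u_{\mu'}$ and $\mu'$ runs over the dyadic numbers in $[4\mu,\kappa/4]$.

The function $H(\lambda)=\chi(2\lambda/\mu')$ satisfies $H(D)q=q$ and $H(D)v_{\mu'}=H'(D)v_{\mu'}=0$. A second use of \eqref{eq:duh} and \eqref{eq:E} gives
\[
|\ip{\vp v_{\mu'},q}|=|\ip{[H(D),\vp]v_{\mu'},q}|=|\mathcal E_{H'}(v_{\mu'},q)|
\les\frac\vartheta{\mu'}\,\Xi(\mu')^{1/2}\,\mu\,\Xi(\mu)^{1/2}
=\Big(\frac\mu{\mu'}\Big)^{1/2}\vartheta\,\Xi(\mu).
\]
These terms sum to $O(\vartheta\,\Xi(\mu))$. Finally, $q=\chi(4D/\kappa)q$, so \eqref{eq:top} gives
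\[
|\ip{\vp u,q}|\les\ep\kappa^{-1}\Omega^{1/2}\mu\,\Xi(\mu)^{1/2}\le\ep\,\Xi(\mu).
\]
The proposition follows because $\vartheta\,\Xi(\mu)=\ep\Omega\,(\mu/\kappa+1/(\mu\ell))$.
\end{proof}

\section{Short times -- Proof of Theorem \ref{thm:eta}}

At very short times, higher derivatives of $F$ enter. We first assume that
\begin{equation}\label{eq:smooth}
\|\nabla^kF\|_\infty\le C_kR^{(k+1)/2}\qquad(k\ge1),
\end{equation}
and we let constants depend on finitely many of the $C_k$.

\begin{prop}\label{prop:short}
If \eqref{eq:smooth} holds, then $|\tr_y(De^{-tD^2})|\les R^{m+1}t^{1/2}$ for $0<t\le4/R$.
\end{prop}

\begin{proof}
Take $\mu=\sqrt R$ in \S\ref{sub:twist}. On $|x|\le4$, the dilated metric $\mathsf g$ differs from the flat metric $\mathsf g_0$ by $O(1/\mu)$ in every $C^k$. By \eqref{eq:smooth}, also $\alpha=O(1/\mu)$ in every $C^k$. Let $\zeta_0$ be a radial cutoff, equal to $1$ for $|x|\le2$ and supported in $|x|\le3$. On $\R^n/8\mathbb Z^n$, let $E_\theta$ be the Dirac operator with metric and potential
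\[
\mathsf g_0+\theta\mu\zeta_0(\mathsf g-\mathsf g_0),\qquad\zeta_0(A^B+\theta\mu\alpha),\qquad0\le\theta\le1/\mu .
\]
This family is uniformly elliptic, and its coefficients are bounded with all derivatives in $(x,\theta)$. The operator $E_{1/\mu}$ agrees with $D/\mu$ on $|x|\le2$. As in Lemma \ref{lem:sym}, $f(E_0)(0,0)=0$ for odd $f$.

Let $f_\tau(\lambda)=\lambda e^{-\tau\lambda^2}$, $0<\tau\le4$. The small-time expansion of the heat kernel of a smooth family may be differentiated in space and in the parameter, and its remainders are controlled by finitely many derivatives of the coefficients \cite[Chapter 2]{BGV}. By the Bismut--Freed theorem, the terms of order lower than $\tau^{1/2}$ in $\tr f_\tau(E_\theta)(0,0)$ vanish for every $\theta$. Hence $\p_\theta\tr f_\tau(E_\theta)(0,0)=O(\tau^{1/2})$, and
\[
|\tr f_\tau(E_{1/\mu})(0,0)|\les\tau^{1/2}/\mu .
\]

Define $k_\tau$ by $\hat k_\tau=(1-\chi)\hat f_\tau$. It is odd, and it is $O(\tau^{1/2})$ in $\Sch$. Duhamel's formula and elliptic regularity on the torus give $\p_\theta k_\tau(E_\theta)(0,0)=O(\tau^{1/2})$, so $k_\tau$ obeys the last estimate too. By finite propagation speed,
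\[
\tr_y(f_\tau-k_\tau)(D/\mu)=\mu^n\tr(f_\tau-k_\tau)(E_{1/\mu})(0,0)=O(R^m\tau^{1/2}).
\]
Proposition \ref{prop:high}(b) gives the same bound for $\tr_yk_\tau(D/\mu)$. Now put $\tau=Rt$.
\end{proof}

\begin{prop}\label{prop:density}
If \eqref{eq:smooth} holds, then $|\eta_y|\les R^m$ for every $y$.
\end{prop}

\begin{proof}
Let $\mu_+$ be the dyadic number in $(\sqrt R/2,\sqrt R]$. Let $\mu_-$ be the dyadic number in $[1/\ell,2/\ell)$ if $y$ is regular, and $\mu_-=\kappa(y)$ otherwise. By Proposition \ref{prop:short}, the times $t\le\mu_+^{-2}$ contribute $O(R^m)$ to $\eta_y$. The other times contribute $\tr_y[\sgn(D)\erfc(|D|/\mu_+)]$. We have
\[
\sgn(\lambda)\erfc(|\lambda|/\mu_+)=\sgn(\lambda)\chi(\lambda/\mu_-)+\sum_{\substack{\mu_-<\mu\le\mu_+\\ \mu\text{ dyadic}}}g_0(\lambda/\mu)+g_1(\lambda/\mu_+),
\]
where $g_0(\lambda)=\sgn(\lambda)(\chi(\lambda)-\chi(2\lambda))$ and $g_1(\lambda)=\sgn(\lambda)(\erfc|\lambda|-\chi(\lambda))$ are odd Schwartz functions.

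The first term contributes at most $N_y(\mu_-)\les R^m$. Proposition \ref{prop:lowcancel} applies to the terms with $\mu\le\kappa/8$. Proposition \ref{prop:high}(b) applies to all the others; for $\mu=\kappa/4$, use it at the scale $\kappa$ with $g_0(4\,\cdot)$. The resulting geometric series sum to $O(R^m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
Theorem \ref{thm:size} bounds $\dim\ker D$, so it remains to remove the assumption \eqref{eq:smooth}. Take $R\sim1+\|F\|_{C^1}$, let $\triangle$ be the Hodge Laplacian, and put
\[
a=-\int_0^{1/R}e^{-t\triangle}d^*F\,dt,\qquad\text{so that}\qquad F+da=e^{-\triangle/R}F .
\]
The standard estimates for $e^{-t\triangle}$ give $\|a\|_\infty\les1$ and $\|F+da\|_{C^k}\les_kR^{(k+1)/2}$ for $k\ge1$. Proposition \ref{prop:density} and Theorem \ref{thm:size} therefore give $\bar\eta(D_1)=O(R^m)$ for $D_1=D-\gamma(a)$.

In \eqref{eq:APS} with $r=1$, the integral is $O(R^m)$. The eigenvalues move by at most $\|a\|_\infty$, so $|\SF(1)|\le\int_YN_y(\|a\|_\infty)\,dy\les R^m$. Hence $\bar\eta(D)=O(R^m)$.
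\end{proof}

\section{The second term -- Proof of Theorem \ref{thm:limit}}

In this section $D=D_r$, $R=Cr$ and $\mu=\sqrt R$. Condition \eqref{eq:smooth} holds, so $r^{-m}\eta_y$ and $r^{-m}N_y(0)$ are bounded uniformly in $y$. By dominated convergence, it suffices to find their limits for almost every $y$.

Let $Y'=\{(da)^m\ne0\}$. The vector field $*(da)^m$ is divergence free and tangent to the characteristics. By Poincar\'e recurrence, almost every point lies on a characteristic of infinite length in both directions. We fix $y\in Y'$ whose characteristic has this property and is not closed. Constants may now depend on $y$. For large $r$, the point $y$ is regular, $\kappa\sim\sqrt r$ and $\ell\sim1$. On compact subsets of $Y'$, the vector fields $\nu$ of $da$ and of $F+r\,da$ differ by $O(1/r)$ in $C^1$. Put
\[
\Gamma(t)=\sqrt{t/\pi}\,\tr_y(De^{-tD^2}),\qquad\text{so that}\qquad\eta_y=\int_0^\infty\Gamma(t)\,\frac{dt}t .
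\]

\subsection{Computation of the first derivative}

\begin{lem}\label{lem:first}
Let $\phi(x)=x/\sinh^2x-1/x$. For fixed $\tau>0$, with $b_j,e_j,\nu$ those of $da$,
\[
\lim_{r\to\infty}r^{-m}\Gamma(\tau/r)=-\frac{b_1\cdots b_m}{2(2\pi)^{m+1}}\sum_j\phi(\tau b_j)\,d\nu(e_{2j-1},e_{2j}).
\]
\end{lem}

\begin{proof}
Let $t=C\tau$ and $f(\lambda)=\lambda e^{-t\lambda^2}$. Here $\Theta\les1$ and $\ep_0+\ep_1^2\les1/r$. If $\alpha_2$ is the quadratic Taylor part of $\alpha$, then $|\zeta\alpha-\alpha_2|\les r^{-1}\ip x^6$. By \eqref{eq:L}, $\mathcal L_B$ extends to forms with quadratic coefficients. Taylor's formula, \eqref{eq:ker} and transference give
\[
\Gamma(\tau/r)=\mu^n\big(\sqrt{t/\pi}\,\mathcal L_B(\alpha_2)+O(1/r)\big).
\]

The functional $\mathcal L_B$ is invariant under $SO(2)^m$, and it vanishes on exact forms by gauge invariance. After averaging, $\alpha_2$ equals $\sum(p_j|z_j|^2dx_n+q_jx_n\omega_j)$ modulo an exact form. The coefficient $p_j$ is determined by
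\[
4p_j=\sum_{k=2j-1,2j}\frac{\p}{\p x_k}(d\alpha_2)_{kn},
\]
an expression which averaging does not change. Differentiating $\iota_\nu dA=0$ at the origin shows that $4p_j=-\mu^{-1}\beta_j\,d\nu(e_{2j-1},e_{2j})$, where for the moment $\nu$ and $e_j$ belong to $F+r\,da$.

The terms $x_n\omega_j$ contribute nothing. To see this, choose a spinor basis in which $\gamma_1,\gamma_3,\dots,\gamma_{2m-1}$ are imaginary and the other $\gamma_k$ are real. Compose complex conjugation with the reflection of $x_2,x_4,\dots,x_{2m}$ and $x_n$. This antiunitary map commutes with $P_B$ and anticommutes with $\gamma(x_n\omega_j)$. The trace that defines $\mathcal L_B(x_n\omega_j)$ is real, and is therefore even in $\theta$.

Let $w=|z_j|^2$, and take the Fourier transform in $x_n$, with dual variable $\xi$. The $\theta$-derivative of $(P'+\gamma_n(\xi-\theta w))^2$ at $0$ is $-2\xi w+i\gamma(dw)\gamma_n$. Since $w(0)=0$, Duhamel's principle and integration in $\xi$ give
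\[
\mathcal L_B(w\,dx_n)=\frac1{\sqrt{4\pi t}}\int_0^t\tr\Big[\frac{\gamma_n}te^{-(t-s)P'^2}we^{-sP'^2}-iP'e^{-(t-s)P'^2}\gamma(dw)\gamma_ne^{-sP'^2}\Big](0,0)\,ds .
\]
Insert \eqref{eq:mehler}, \eqref{eq:dmehler} and $\gamma_n=\prod(-\sigma_k)$. By parity only the $j$th plane contributes to the factor $P'$, and each plane $k\ne j$ gives a factor $\beta_k/2\pi$. With $\beta=\beta_j$, the $j$th plane gives
\[
\int_0^t\Big(\frac{2\sinh t\beta}t-\frac{2\beta\sinh s\beta}{\sinh((t-s)\beta)}\Big)\frac{\sinh s\beta\,\sinh((t-s)\beta)}{\pi\sinh^2t\beta}\,ds=\frac{\phi(t\beta)}\pi .
\]
Therefore
\[
\sqrt{t/\pi}\,\mathcal L_B(\alpha_2)=\frac1{2\pi^2}\sum_jp_j\phi(t\beta_j)\prod_{k\ne j}\frac{\beta_k}{2\pi}
=-\frac{\beta_1\cdots\beta_m}{2(2\pi)^{m+1}\mu}\sum_j\phi(t\beta_j)\,d\nu(e_{2j-1},e_{2j}).
\]
The last sum pairs $d\nu$ with a continuous function of the skew matrix $tB$, and $tB\to\tau\,da(y)$. Multiplying by $r^{-m}\mu^n$ and letting $r\to\infty$ proves the lemma.
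\end{proof}

\subsection{Long times}

\begin{lem}\label{lem:long}
Every weak limit of $\mathfrak m_r=r^{-m}\sum|\psi_k(y)|^2\delta_{\lambda_k}$ is a multiple of Lebesgue measure.
\end{lem}

\begin{proof}
Let $I\subset[-T,T]\setminus\{0\}$ be compact, and let $\Phi_t$ be the flow of the field $\nu$ of $da$. Choose a ball $U$ about $y$ so small that the sets $\Phi_t(U)$, $|t|\le T$, stay in a compact subset of $Y'$, and $\Phi_t(U)\cap U=\emptyset$ for $t\in I$. Put $u=\chi(D/c\mu)\delta_y$ and $u(t)=e^{-itD}u$. Take $c>0$ so small that Proposition \ref{prop:high}(c) applies near that compact set with $f=\chi(\cdot/2c)$. If $K$ lies in this set and $K'$ contains a neighborhood of $K$ of fixed width, integrating that estimate over the centers gives
\begin{equation}\label{eq:locQ}
\|Qu(t)\|_K\les r^{-1/2}\|u(t)\|_{K'}+r^{-1}\|u\| .
\end{equation}

Let $h$ be real and smooth, with $h=0$ near $y$ and $1-h\in C_c^\infty(U)$. Let $h_t=h\circ\Phi_{-t}$, extended by $1$. Proposition \ref{prop:high}(a) gives $\|u\|\les r^{n/4}$ and $\|hu\|\les r^{n/4-1}$. Since $\dot h_t=-dh_t(\nu)$, \eqref{eq:cliff} gives
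\[
\frac d{dt}\|h_tu(t)\|^2=2\operatorname{Re}\ip{\gamma(dh_t)Qu(t),h_tu(t)} .
\]
By \eqref{eq:locQ}, $\|h_tu(t)\|\les r^{n/4-1/2}$ for $|t|\le T$ and every such $h$. Apply this to a second cutoff that equals $1$ near $\supp h$, and insert the result in \eqref{eq:locQ}. The bound improves to $\|h_tu(t)\|\les r^{n/4-1}$. For $t\in I$, at every point either $h=1$ or $h_t=1$. Hence
\[
|\ip{u(t),u}|\les r^{n/2-1}=r^{m-1/2}\qquad(t\in I).
\]

By Theorem \ref{thm:size}, the measures $\mathfrak m_r$ have uniform polynomial growth, so the factor $\chi(\lambda/c\mu)^2$ does not affect their limits. The Fourier transform of any limit is thus supported at $0$, and the limit has a nonnegative polynomial density. By Theorem \ref{thm:size} again, its mass on $[-\lambda,\lambda]$ is $O(\lambda)$ for large $\lambda$. So the density is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
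Lemma \ref{lem:long} gives $r^{-m}N_y(0)\to0$. For each $t_0>0$ it also gives
\[
r^{-m}\int_{t_0}^\infty\Gamma(t)\,\frac{dt}t=\int\sgn(\lambda)\erfc(\sqrt{t_0}\,|\lambda|)\,d\mathfrak m_r(\lambda)\longrightarrow0 .
\]

For $1/R\le t\le1$, split the odd function $\sqrt t\,\lambda e^{-t\lambda^2}$ using the dyadic cutoffs $\chi(\lambda/\mu')$ with $\mu_-\le\mu'\le\kappa/8$. The lowest piece contributes $O(r^m\sqrt t)$ to $\Gamma(t)$, by Proposition \ref{prop:lowsize}. The highest contributes $O(r^m(rt)^{-1})$, by Proposition \ref{prop:high}(b). As a function of $\lambda/\mu'$, the piece at scale $\mu'$ has seminorms $O(\min\{\mu'\sqrt t,(\mu'\sqrt t)^{-1}\})$. By Proposition \ref{prop:lowcancel}, it contributes at most this factor times $Cr^m(\mu'/\sqrt r+1/\mu')$. Summing,
\[
|\Gamma(t)|\les r^m\big((rt)^{-1/4}+t^{1/4}\big).
\]
So the times $T/r\le t\le t_0$ contribute $O(T^{-1/4}+t_0^{1/4})$ to $r^{-m}\eta_y$.

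For $t\le T/r$, the last bound and Proposition \ref{prop:short} allow us to integrate Lemma \ref{lem:first} by dominated convergence. Let $r\to\infty$, and then let $T\to\infty$ and $t_0\to0$. Since
\[
\int_0^\infty\phi(x)\,\frac{dx}x=\Big[\frac1x-\coth x\Big]_0^\infty=-1,
\]
we find that $r^{-m}\eta_y$ converges to $\frac12(2\pi)^{-m-1}b_1\cdots b_m\sum_jd\nu(e_{2j-1},e_{2j})$. Integration over $Y$ completes the proof.
\end{proof}

\end{document}
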